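\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cp}{cap}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{lemmaA}{Lemma A}
\numberwithin{equation}{section}

\begin{document}

\title[Displacement exponent of 2D RWDE]{The displacement exponent of 2D random walks in isotropic Dirichlet environment}
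\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random walk in Dirichlet environment (RWDE) on $\Z^2$ with all weights equal to $\alpha$, also known as the directed edge reinforced random walk. We prove that for every $\alpha>0$, almost surely, its maximal displacement after $n$ steps is $n^{\min(1,6\alpha)/2+o(1)}$, and that it visits $L^{2-o(1)}$ sites before leaving a box of size $L$. Thus the exponent is the diffusive one unless single edges trap the walk, and there is no other strong disorder phase. The proof combines time reversal with two results on general i.i.d.\ planar environments with rotation invariant law: a Harnack inequality holds with positive probability at every scale, and the drift is asymptotically a function of the weights of cycles.
\end{abstract}

\maketitle

\section*{Introduction}

Consider a random walk in an i.i.d.\ random environment (RWRE) on $\Z^d$ whose law has no preferred direction. The distance it travels in $n$ steps is classically known in three situations. It is of order $(\log n)^2$ when $d=1$ \cite{Sinai}. It is of order $\sqrt n$ for balanced environments \cite{Lawler}, and for small isotropic perturbations of the simple random walk when $d\ge3$ \cite{BK} (see also \cite{SZ,BZ}). The plane is the critical case. Marinari, Parisi, Ruelle and Windey \cite{MPRW} suggested that logarithmic slowdown could persist there. The renormalization group computations of Luck \cite{Luck} and Fisher \cite{Fisher} then predicted the exponent $1/2$ at weak disorder, leaving strong disorder undecided. Anomalous behavior does occur in correlated environments \cite{Durrett,BD,BDG}. We know of no published determination of the exponent for a planar i.i.d.\ environment with symmetric law which is not balanced.

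One obstacle is the lack of a stationary state. For random walks in Dirichlet environment (RWDE), time reversal provides an invariant probability for the process viewed from the particle in dimension $d\ge3$, when traps are weak enough \cite{Sabot13}. Perrel and Sabot \cite{PS} showed that a recurrent planar RWDE has no such measure. Their result does not say how wildly the invariant measure of the quenched walk fluctuates. If its logarithm behaved like a Gaussian free field, one would expect an anomalous exponent, as in \cite{BDG}.

In this paper we determine the exponent of the planar RWDE with equal weights $\alpha$, for every $\alpha>0$. With $\kappa=6\alpha$, we prove that almost surely
\[
\max_{t\le n}|X_t|=n^{\frac12\min(1,\kappa)+o(1)}.
\]
The slowdown for $\kappa<1$ is exactly the one caused by traps made of a single edge. On the torus of size $N$, the logarithm of the invariant measure has variance $o(\log N)$, so the free field scenario never occurs. We do not prove an invariance principle, we do not treat unequal weights, and we neither use nor prove recurrence.

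The proof starts with two statements which need no Dirichlet structure. The first is a crossing estimate of Russo--Seymour--Welsh type, which yields a Harnack inequality. The second concerns the field $a(x,y)=\frac12\log(\w(x,y)/\w(y,x))$: its large scale averages are, up to a negligible error, local functions of the weights of cycles. Time reversal reverses cycles, and the gradient of the logarithm of the invariant measure is the sum of $a$ and its time reversal. The main terms therefore cancel, and the invariant measure is flat up to subpolynomial factors. This excludes subdiffusion. To exclude superdiffusion, we show that a polynomially large stationary flux would make exit laws deterministic, and that this would force the same flux at all smaller scales.

The idea of resampling the environment while keeping its cycle weights fixed comes from the proof of the product-ratio identity in \cite{PS}. The use of flows to estimate Dirichlet environments comes from \cite{Sabot11}. Making planar walks meet, and using their independence until they do, goes back to Zerner and Merkl \cite{ZM}. The variational problem of Section~\ref{sec:cycles} is modelled on Varadhan's non-gradient method \cite{Varadhan}, and its analysis adapts the Kagan--Linnik--Rao characterization of the normal law \cite{KLR}. The variance estimate of Section~\ref{sec:flux} is in the spirit of \cite{GO}.

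\section{The model and known results}

\subsection{Random walks in random environment on the plane}

An environment $\w$ on $\Z^2$, or on the torus $\TT_N=(\Z/N\Z)^2$, is a family of positive nearest neighbor transition probabilities $\w(x,y)$. We write $\PP$ for the law of $\w$, $\tau_x$ for the translations, $\sP^\w_x$ for the quenched law of the walk $X$, and $\sP_x=\EE\,\sP^\w_x$ for its annealed law. Let $J$ be the rotation by $\pi/2$. Our general assumption is
\begin{equation}\tag{I}\label{I}
\text{the vectors $\w(x,x+\cdot)$ are i.i.d., and $\PP$ is invariant under $J$.}
\end{equation}
In the \emph{isotropic Dirichlet environment} with weight $\alpha>0$, we have $\w(x,y)=W(x,y)/\sum_zW(x,z)$, where the $W(x,y)$ are i.i.d.\ with law $\Gamma(\alpha,1)$. The annealed walk is then the directed edge reinforced random walk \cite{ST17}. We set $\kappa=6\alpha$.

We denote by $|\cdot|$ the Euclidean norm, and by $B(x,r)$ the set of sites at $\ell^\infty$ distance at most $r$ from $x$. We use the stopping times
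\[
H_A=\inf\{t\ge0:X_t\in A\},\qquad H^+_A=\inf\{t\ge1:X_t\in A\},\qquad T_D=H_{D^c}.
\]
The Green function of the walk killed at $T_D$ is $G_D$. A function is \emph{harmonic in $D$} if $h(x)=\sum_y\w(x,y)h(y)$ for $x\in D$. The \emph{weight} $\w(\sigma)$ of a path or a cycle $\sigma$ is the product of its transition probabilities, and $\check\sigma$ is the reversed path. The constants $c,C>0$ may change from line to line.

\subsection{Invariant measure and capacity on the torus}

On $\TT_N$, let $\pi$ be the invariant measure of the quenched walk, normalized by $\sum_x\log\pi(x)=0$. The reversed environment is $\check\w(x,y)=\pi(y)\w(y,x)/\pi(x)$. It satisfies $\check\w(\sigma)=\w(\check\sigma)$ for every cycle $\sigma$. Recall that for $A\neq\emptyset$,
\begin{equation}\label{kac}
\sum_{x\in A}\pi(x)\,\sE^\w_x\big[\#\{0\le t<H_A^+:X_t=z\}\big]=\pi(z).
\end{equation}
For $A\subset D\subsetneq\TT_N$, we set
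\[
\cp(A,D)=\sum_{x\in A}\pi(x)\,\sP^\w_x(T_D<H^+_A).
\]
Measure time so that each site $x$ is visited at rate $\pi(x)$. Then $\cp(A,D)$ is the rate of passages from $A$ to $D^c$. It is also the rate of the excursions in $D$ which meet $A$. In particular it is increasing and subadditive in $A$, and decreasing in $D$.

\subsection{Known results}

We use three facts about the isotropic Dirichlet environment.

\begin{lemma}[Time reversal, \cite{Sabot11,ST11}]\label{reversal}
On $\TT_N$, $\check\w$ and $\w$ have the same law.
\end{lemma}

\begin{lemma}[Finite traps, Theorem~3 of \cite{Tournier}]\label{traps}
If $D\subset\Z^2$ is finite, $x\in D$ and $0<s<\kappa$, then $\EE[G_D(x,x)^s]<\infty$.
\end{lemma}

\begin{lemma}[Product-ratio identity, Lemma~2.1 of \cite{PS}]\label{ratio}
Let $x\ne y$ in $\TT_N$, and let $\beta_x,\beta_y$ be independent $\Gamma(4\alpha,1)$ variables, independent of $\w$. Define $\Gamma>0$ and $S$ by
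\[
\Gamma e^{S}=\beta_x\sP^\w_x(H_y<H_x^+),\qquad\Gamma e^{-S}=\beta_y\sP^\w_y(H_x<H_y^+).
\]
Given $\Gamma$, the density of $S$ is proportional to $e^{-2\Gamma\cosh s}$.
\end{lemma}

\section{Main results}

\subsection{Two results for general planar environments}

We say that $\w$ is \emph{$K$-Harnack at $(x,n)$} if every $h\ge0$ which is harmonic in $B(x,30n)$ satisfies $\max_{B(x,n)}h\le K\min_{B(x,n)}h$.

\begin{theorem}[Harnack inequality]\label{harnack}
Assume \eqref{I}. There are $K,p>0$ and $n_0$ such that the following holds for $n\ge n_0$. There is an event of probability at least $p$, depending only on the environment in $B(0,30n)\setminus B(0,n)$, on which $\w$ is $K$-Harnack at $(0,n)$. In particular, almost surely, all positive harmonic functions on $\Z^2$ are constant.
\end{theorem}

Earlier results of this kind concern balanced environments \cite{BCDG}, or environments which are stationary for the walk \cite{BDKY}. Theorem~\ref{harnack} is proved in Section~\ref{sec:harnack}.

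Set $a_i=\frac12\log\big(\w(0,e_i)/\w(e_i,0)\big)$ for $i=1,2$. These variables are centered under \eqref{I}, when integrable. For centered square integrable functions $f,g$ of finitely many sites, let
\[
\langle f,g\rangle_*=\sum_{x\in\Z^2}\EE[f(\w)g(\tau_x\w)],\qquad\|f\|_*^2=\langle f,f\rangle_*.
\]
Thus $\|f\|_*^2$ is the asymptotic variance per site of the sums of translates of $f$. A \emph{cycle function} is a bounded centered Borel function of the weights of finitely many cycles.

\begin{theorem}[Cycles determine the drift]\label{cycles}
Assume \eqref{I} and $\EE[\log^2\w(0,e_1)]<\infty$. Then $\inf_F\|a_i-F\|_*=0$ for $i=1,2$, where $F$ ranges over cycle functions.
\end{theorem}

This is proved in Section~\ref{sec:cycles}.

\subsection{The isotropic RWDE}

Let $T_L=T_{B(0,L)}$, and let $R_L=\#\{X_0,\dots,X_{T_L}\}$. The following is our main result. It is proved in Section~\ref{sec:main}.

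\begin{theorem}\label{main}
For every $\alpha>0$, $\sP_0$-almost surely,
\[
\lim_{L\to\infty}\frac{\log T_L}{\log L}=\frac{2}{\min(1,\kappa)},\qquad\lim_{L\to\infty}\frac{\log R_L}{\log L}=2.
\]
Consequently, $\max_{t\le n}|X_t|=n^{\frac12\min(1,\kappa)+o(1)}$ and $\#\{X_0,\dots,X_n\}=n^{\min(1,\kappa)+o(1)}$.
\end{theorem}

It rests on quantitative forms of two estimates on the stationary state, proved in Sections~\ref{sec:flat} and~\ref{sec:flux} respectively.

\begin{theorem}\label{torus}
For every $\alpha>0$, on $\TT_N$ as $N\to\infty$:
\begin{enumerate}
\item $\EE[\log^2\pi(0)]=o(\log N)$;
\item for every $\delta>0$, $\PP\big(\cp(B(0,N/10),B(0,N/5))>N^\delta\big)\to0$.
\end{enumerate}
\end{theorem}

\subsection{Conjecture}

Theorem~\ref{main} identifies the exponent in the following statement, which we expect to hold but do not prove.

\begin{conjecture}
If $\kappa>1$, then for almost every environment, $X_{\lfloor nt\rfloor}/\sqrt n$ converges in law to a non-degenerate Brownian motion.
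\end{conjecture}

\section{Proof of the Harnack inequality}\label{sec:harnack}

We assume \eqref{I}. We first chain short pieces of walks, to show that the annealed walk can follow a long thin tube. We then arrange four tubes into a circuit. Two elementary facts are used.
\begin{itemize}
\item[(A)] Let $\gamma_1,\dots,\gamma_m$ be finite paths such that no two of them make a step from the same site. Then $\EE\prod_j\w(\gamma_j)=\prod_j\EE\,\w(\gamma_j)$. Hence a family of stopped paths with this property has the same probability for walks in a common environment as for independent annealed walks.
\item[(B)] Let $v(z)=\sP^\w_z(H_A\le T_D)$. By the strong Markov property, the quenched probability that $H_A\le T_D$ and that the walk visits $\{v<\eps\}$ before $H_A$ is at most $\eps$.
\end{itemize}

\subsection{Following a tube}

\begin{lemma}\label{tube}
There is $c_0>0$ such that, for all large $n$, there is a unit vector $u=u(n)$ with the following property. With $\sP_0$-probability at least $c_0$, the walk reaches $\{x\cdot u\ge30n\}$ and, up to that time,
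\[
|X_t\cdot Ju|\le n,\qquad(X_t-X_{t'})\cdot u\ge-n\quad\text{for all }t'\le t.
\]
\end{lemma}

\begin{proof}
Set $s=n/20$, $m=1000$ and $\eps=10^{-5}$. Split the unit circle into $q$ arcs of length at most $\eps$, and set $r=\eps s/(10q^3(m+1))$.

Consider a walk stopped when it first reaches Euclidean distance $s'\ge s$ from its starting point. Its \emph{initial piece} is the part up to the first time at distance at least $r$ from the starting point. Its \emph{final piece} is the part from the last time at distance at least $r$ from the endpoint. Its \emph{type} is the triple of arcs containing the directions of the displacements of the initial piece, the whole path and the final piece.

For each radius $s'=s+10ri$, $0\le i<q^3(m+1)$, some type has annealed probability at least $q^{-3}$. So one type has this property for radii $s\le s_0<\dots<s_m\le(1+\eps)s$ with gaps at least $10r$. Pick unit vectors $w^{\rm in},w,w^{\rm fin}$ in its three arcs, and $\iota\in\{0,1\}$ with $|w^{\rm in}\wedge J^\iota w^{\rm fin}|\ge2^{-1/2}$. Since $J^{-1}=-J$, we also have $|J^\iota w^{\rm in}\wedge w^{\rm fin}|\ge2^{-1/2}$. Set $J_j=J^\iota$ for odd $j$ and $J_j=\mathrm{Id}$ for even $j$.

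Let $x_0=0$, and let $x_1,\dots,x_m$ be independent and uniform in $B(0,2ms)$. Let $\gamma_j$ be independent annealed walks from $x_j$, stopped at distance $s_j$. Consider the event $\cE'$ that each $\gamma_j$ has the chosen type rotated by $J_j$, and that for $j\ge1$ the final piece of $\gamma_j$ meets the initial piece of $\gamma_{j-1}$. Given paths of these types and $x_{j-1}$, Lemma~A in the appendix provides at least $r^2/2$ values of $x_j$ for which the two pieces meet. All of them satisfy
\[
|x_j-x_{j-1}+sJ_jw|\le3\eps s,\qquad|x_j-x_{j-1}|\ge s_j-2r-2.
\]
Hence $\cE'$ has probability at least some $c'>0$ independent of $n$. Set $\bar w=(w+J^\iota w)/2$, so that $|\bar w|\ge2^{-1/2}$. On $\cE'$ we have
\begin{equation}\label{aligned}
|x_j+js\bar w|\le s\qquad(0\le j\le m).
\end{equation}
Moreover $|x_j-x_{j-1}|>s_{j-1}+r+2$, and $|x_j-x_i|\ge1.4s$ for $i\le j-2$. So the initial piece of $\gamma_j$ is disjoint from $\gamma_0,\dots,\gamma_{j-1}$.

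Now, successively for $j=1,\dots,m$, stop $\gamma_j$ if it hits the union $\cK_{j-1}$ of $\gamma_0$ and the previous stopped paths. Let $\cE$ be the event that \eqref{aligned} holds and that each $\gamma_j$, $j\ge1$, does hit $\cK_{j-1}$. On $\cE'$ all initial pieces are kept, so $\cE'\subset\cE$. By (A), $\cE$ still has probability at least $c'$ when the walks run in a common environment, which we assume from now on.

Apply (B) to each walk, conditionally on $\w$, the starting points and the previous walks, with $\eps'=c'/(2m)$. With probability at least $c'/2$, the event $\cE$ holds together with the following: for $j\ge1$, from every point of the stopped path $\gamma_j$, the quenched probability of hitting $\cK_{j-1}$ no later than reaching distance $s_j$ from $x_j$ is at least $\eps'$. A further walk from $x_m$ then has quenched probability at least $(\eps')^m$ of reaching $\cK_0$ through stages with decreasing indices $j$, staying within $3s$ of $-js\bar w$ during stage $j$. Such a trajectory, translated by $-x_m$, has the required properties with $u=\bar w/|\bar w|$. Since $x_m$ is independent of $\w$, translation invariance concludes the proof.
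\end{proof}

\subsection{Circuits}

We use the coordinates $\xi=x\cdot u$ and $\zeta=x\cdot Ju$. Set
\[
U_0=\{|\xi|\le16n,\ |\zeta+10n|\le2n\},
\]
and let $z_0$ be a site nearest to $(\xi,\zeta)=(-14n,-10n)$. The \emph{starting region} of $U_0$ is $U_0\cap\{\xi\le-13n\}$. A walk started there \emph{crosses} $U_0$ if it reaches $\{\xi\ge13n\}$ without leaving $U_0$. Its \emph{first half} is the part up to the first time when $\xi\ge0$. We transport these notions to $U_i=J^iU_0$ and $z_i=J^iz_0$, for $i\in\Z/4\Z$.

Four walks $X^i$ from the starting regions \emph{form a circuit} if each $X^i$, without leaving $U_i$, completes its first half and then hits the first half of $X^{i+1}$. By planarity, four walks which cross the four rectangles form a circuit.

\begin{lemma}\label{circuit}
Suppose that in the environment $\w$, independent walks from some four points form a circuit with probability at least $q>0$. Then $\w$ is $(21/q)^5$-Harnack at $(0,n)$.
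\end{lemma}

\begin{proof}
Let $h\ge0$ be harmonic in $B(0,30n)$. Set $M=\max_{B(0,n)}h$, which we may assume positive, and $\eps=q/21$. Each $h(X^i)$, stopped when $X^i$ leaves $U_i$, is a non-negative martingale. So for each $l$, it goes from below $\eps^{l+1}M$ to $\eps^lM$ or more with probability at most $\eps$. As $20\eps<q$, there is a realization of the circuit in which this happens for no $i$ and no $l\in\{0,\dots,4\}$.

Let $t_i$ be the time at which $X^i$ hits the first half of $X^{i+1}$. Let $t'_{i+1}<t_{i+1}$ be a time of this first half with $X^{i+1}_{t'_{i+1}}=X^i_{t_i}$. The pieces $X^i[t'_i,t_i]$ form a closed path $\sigma\subset B(0,23n)$ which winds once around $B(0,n)$. By the maximum principle, $\{h\ge M\}$ contains a path from $B(0,n)$ to the outside of $B(0,30n)$. This path meets $\sigma$, say on the piece $X^i[t'_i,t_i]$.

It follows that $h\ge\eps M$ at $X^i_{t'_i}=X^{i-1}_{t_{i-1}}$, and hence $h\ge\eps^2M$ on $X^{i-1}[0,t_{i-1}]$. Three more steps backward around the circuit give $h\ge\eps^5M$ on all of $\sigma$. By the minimum principle, the same bound holds on $B(0,n)$.
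\end{proof}

\begin{proof}[Proof of Theorem~\ref{harnack}]
Take independent annealed walks $X^i$ from $z_i$. With probability at least $c_0^4$, each one realizes the rotated event of Lemma~\ref{tube}. They then cross the rectangles, and $X^i$ stays outside $U_{i-1}$ between the end of its first half and the end of its crossing. Stop $X^i$ when it hits the first half of $X^{i+1}$. No two of the stopped paths make a step from the same site. By (A), four walks in a common environment form a circuit with annealed probability at least $c_0^4$.

So, with $\PP$-probability at least $c_0^4/2$, the quenched probability of a circuit is at least $c_0^4/2$. This event depends only on the environment in $\bigcup_iU_i$, and Lemma~\ref{circuit} applies.

The events at the scales $30^jn_0$ are independent, so almost surely infinitely many occur. For a positive harmonic function $h$ on $\Z^2$, applying the inequality to $h-\inf h$ at these scales shows that $h$ is constant.
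\end{proof}

The same independence shows that for $n_0\le r\le R$, outside an event of probability $C(r/R)^c$,
\begin{equation}\label{protect}
\max_{B(x,r)}h\le K\min_{B(x,r)}h\quad\text{for all $h\ge0$ harmonic in $B(x,R)$.}
\end{equation}

\section{Proof that cycles determine the drift}\label{sec:cycles}

By rotation it suffices to treat $i=1$. Suppose that $r_*=\inf_F\|a_1-F\|_*^2>0$. We show that the residual left by an almost optimal $F$, averaged over a box, becomes a Gaussian variable independent of the cycle weights in the box. This contradicts the Harnack inequality, which bounds the residual given these weights.

Choose cycle functions $F_j$ with $r_j=\|a_1-F_j\|_*^2\le r_*+1/j$, and set $y=(y_1,y_2)=(a_1-F_j,a_2)$. For every cycle function $G$ and every real $\lambda$, we have $\|y_1-\lambda G\|_*^2\ge r_*$. Therefore
\begin{equation}\label{orth}
|\langle y_1,G\rangle_*|\le j^{-1/2}\|G\|_*.
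\end{equation}
Let $Q=[-31,31]^2$, of area $|Q|$, and let $Q_0=[-\frac12,\frac12]^2$. Define
\[
Z_0=\frac1n\sum_{x\in nQ_0}y_1(\tau_x\w),\qquad Z=\frac1n\sum_{x\in nQ}y_1(\tau_x\w),\qquad Z_1=\frac1n\sum_{x\in3nQ}y_1(\tau_x\w).
\]
We let $n\to\infty$ first and $j\to\infty$ afterwards. At fixed $j$, the central limit theorem for finite range dependent fields applies to these sums. Let $\cG_n$ be the $\sigma$-field generated by the weights of the cycles contained in $nQ$.

\begin{lemma}\label{bounded}
There is $M$, independent of $j$, such that for large $n$ there is $\cA\in\cG_n$ with $\PP(\cA)\ge p/2$ and $|Z_0|\le M$ almost surely on $\cA$.
\end{lemma}

\begin{proof}
Suppose that $\w$ and $\w'$ give the same weight to all cycles in $nQ$. Then there is $h>0$ such that $\w'(x,z)=\w(x,z)h(z)/h(x)$ for all edges inside $nQ$. Summing over $z$ shows that $h$ is harmonic for $\w$ in $B(0,30n)$. Moreover,
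\[
y_1(\tau_x\w')-y_1(\tau_x\w)=\log h(x+e_1)-\log h(x)\qquad(x\in nQ_0).
\]
The sum telescopes along each of the at most $n+1$ rows. So if $\w$ is $K$-Harnack at $(0,n)$, then $|Z_0(\w')-Z_0(\w)|\le2\log K$.

Let $\cA=\{\PP(|Z_0|\le M\mid\cG_n)=1\}$. Up to a null set, it contains the event that $\w$ is $K$-Harnack at $(0,n)$ and $|Z_0|\le M-2\log K$. Since $\Var Z_0\to r_j\le r_*+1$, Chebyshev's inequality and Theorem~\ref{harnack} give the result.
\end{proof}

Along subsequences, $(Z,Z_0,\one_\cA)$ converges in law as $n\to\infty$, and the limits converge as $j\to\infty$ to some $(\bar Z,\bar Z_0,\chi)$. The pair $(\bar Z,\bar Z_0)$ is centered Gaussian, with $\Var\bar Z=r_*|Q|$ and $\Var\bar Z_0=\EE[\bar Z\bar Z_0]=r_*$. Also $\PP(\chi=1)\ge p/2$, and $|\bar Z_0|\le M$ on $\{\chi=1\}$.

\begin{lemma}\label{indep}
The variables $\bar Z$ and $\chi$ are independent.
\end{lemma}

\begin{proof}
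Take a smooth function $\psi$, compactly supported in the interior of $2Q$, with $\psi(x)=x_2$ near $Q$. The field $\theta=(\partial_2\psi,-\partial_1\psi)$ equals $e_1$ near $Q$ and has integral zero. Let $\theta^n$ be the discrete curl of $n\psi(\cdot/n)$, seen as a function on the faces of $\Z^2$. It is a divergence-free lattice flow which approximates $\theta(\cdot/n)$ uniformly. Set
\[
V=\frac1n\sum_x\sum_{i=1,2}\theta^n(x,x+e_i)\,y_i(\tau_x\w).
\]
The contribution of $a_1$ and $a_2$ to $V$ is a linear combination of the variables $\log(\w(\sigma)/\w(\check\sigma))$, where $\sigma$ is the boundary of a face. So, for large $n$, $G=\one_\cA e^{\mathrm itV}$ is a bounded function of the cycle weights in $2nQ$. Its real and imaginary parts, once centered, are cycle functions with $\|\cdot\|_*\le Cn$. Also $\langle y_1,G-\EE G\rangle_*=n\EE[Z_1G]$. By \eqref{orth},
\begin{equation}\label{stein}
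|\EE[Z_1\one_\cA e^{\mathrm itV}]|\le Cj^{-1/2}.
\end{equation}

The variables $V'=V-Z$ and $Z'=Z_1-Z$ are sums over $x\notin nQ$. Removing the terms at bounded distance from $nQ$ changes them by $o(1)$ in $L^2$, and makes them independent of $(Z,\one_\cA)$. They converge to a Gaussian pair, whose variances are bounded uniformly in $j$ and whose covariance is
\[
\sum_{i=1,2}\langle y_i,y_1\rangle_*\int_{3Q\setminus Q}\theta_i=-r_j|Q|.
\]
Let $\varphi_j(t)=\lim_n\EE[\one_\cA e^{\mathrm itZ}]$. By Gaussian integration by parts, the expectation in \eqref{stein} converges to
\[
-\mathrm i\big(\varphi_j'(t)+r_j|Q|t\,\varphi_j(t)\big)\lim_n\EE[e^{\mathrm itV'}].
\]
Hence $|\varphi_j'(t)+r_j|Q|t\varphi_j(t)|\le Cj^{-1/2}e^{Ct^2}$. Solving this differential inequality and letting $j\to\infty$ gives $\EE[\chi e^{\mathrm it\bar Z}]=\EE[\chi]\,e^{-r_*|Q|t^2/2}$, which is the claim.
\end{proof}

We conclude that, for every $t$,
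\[
p/2\le\PP(\chi=1\mid\bar Z>t)\le\PP(|\bar Z_0|\le M\mid\bar Z>t).
\]
But $\bar Z_0$ is the sum of $\bar Z/|Q|$ and an independent Gaussian variable, so the right-hand side tends to $0$ as $t\to\infty$. This contradiction proves Theorem~\ref{cycles}.

\section{Proof of the flatness of the invariant measure}\label{sec:flat}

From now on, the environment is isotropic Dirichlet. In this section and the next we work on $\TT_N$, with $N$ large.

\subsection{The gradient of $\log\pi$}

\begin{lemma}\label{gradient}
For every $\eps>0$ there are cycle functions $F_1,F_2$ such that $y_i=a_i-F_i$ satisfies $\|y_i\|_*^2\le\eps$ and
\[
\log\pi(x+e_i)-\log\pi(x)=y_i(\tau_x\w)+y_i(\tau_x\check\w).
\]
\end{lemma}

\begin{proof}
The definition of $\check\w$ gives the identity with $a_i$ in place of $y_i$. In particular, $\sum_xa_i(\tau_x\check\w)=-\sum_xa_i(\tau_x\w)$.

By Theorem~\ref{cycles}, there is a cycle function $F$ with $\|a_i-F\|_*^2\le\eps$. Let $F^\dagger$ be the same function of the weights of the reversed cycles, so that $F^\dagger(\w)=F(\check\w)$. It is centered by Lemma~\ref{reversal}. Then $F_i=(F-F^\dagger)/2$ satisfies $F_i(\check\w)=-F_i(\w)$, which gives the identity. Finally,
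\[
\sum_xy_i(\tau_x\w)=\frac12\sum_x(a_i-F)(\tau_x\w)-\frac12\sum_x(a_i-F)(\tau_x\check\w).
\]
Taking $L^2$ norms and using Lemma~\ref{reversal}, we get $N\|y_i\|_*\le N\|a_i-F\|_*$.
\end{proof}

Let $\Lambda_k(x)$ be the average of $\log\pi$ over $B(x,k)$. The first part of the next lemma is Theorem~\ref{torus}(1).

\begin{lemma}\label{moments}
We have $\EE[\Lambda_0(0)^2]=o(\log N)$. For every $s>0$, there are $k\ge1$ and $C$ such that $\EE[e^{s|\Lambda_k(0)|}]\le CN$.
\end{lemma}

\begin{proof}
Let $g$ be a function on $\TT_N$ whose discrete Laplacian is the difference of the uniform probabilities on $\TT_N$ and on $B(0,k)$, and let $\theta=\nabla g$. The classical estimates on the Green function of the torus give, with an absolute constant,
\[
|\theta(z)|\le\frac{C}{k+1+|z|},\qquad|\theta(z+e_i)-\theta(z)|\le\frac{C}{|z|^2}\quad\text{if }|z|>4k.
\]
By summation by parts and Lemma~\ref{gradient},
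\[
\Lambda_k(0)=Y(\w)+Y(\check\w),\qquad Y(\w)=\sum_z\theta(z)\cdot y(\tau_z\w),
\]
and the two terms have the same law. Write $Y=Y_{\rm in}+\sum_{j\ge j_0}Y_j$, where $Y_j$ is the sum over $2^j\le|z|<2^{j+1}$. If $j_0$ is large, the $Y_j$ with $j$ of a given parity are independent. The estimates on $\theta$ show that $\Var Y_j\le C\eps+o(1)$ as $j\to\infty$, uniformly in $N$, with $C$ absolute. Hence $\Var Y\le C\eps\log N+C_\eps$, which proves the first claim.

For the second, recall that $F_i$ is bounded and that $a_i$ has some finite exponential moments. We can thus choose $k$, depending only on $s$ and $\alpha$, such that $\EE[e^{\pm6sY_{\rm in}}]$ is bounded in $N$. Each $Y_j$ is a sum of $O(4^j)$ centered, finite range dependent terms with exponential tails on the scale $2^{-j}$. As $j\to\infty$, its exponential moments of every order therefore remain bounded, and its limit points are centered Gaussian with variance at most $C\eps$. Taking $\eps$ small and then $j_0$ large, we get $\EE[e^{\pm6sY_j}]\le2$ for $j\ge j_0$. H\"older's inequality, applied to $Y_{\rm in}$ and to the even and odd sums, gives $\EE[e^{\pm2sY}]\le CN$. We conclude with the Cauchy--Schwarz inequality.
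\end{proof}

\subsection{Removing the effect of finite traps}

Fix $\eta>0$, and let $k$ be given by Lemma~\ref{moments} with $s=14/\eta$. Let $\mu(x)\in(0,1)$ be the product of $\w(e)$ over all directed edges $e$ inside $B(x,k)$.

\begin{lemma}\label{regular}
There are $k'=k'(\eta)$ and an event $\cR$ of probability at least $1-N^{-10}$ on which, for every $x\in\TT_N$:
\begin{enumerate}
\item $N^{-\eta}\mu(x)\le\pi(x)\le N^\eta/\mu(x)$;
\item there is a square contour $S_x$ centered at $x$, of radius between $1$ and $k'$, such that $\mu\ge N^{-\eta}$ and $\pi\le N^{2\eta}$ on $S_x$, and every simple path along $S_x$ has weight at least $N^{-\eta}$;
\item $\cp(\{x\},B(x,k'))=\pi(x)/G_{B(x,k')}(x,x)\le CN^{2\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{moments}, $|\Lambda_k(x)|\le\eta\log N$ for all $x$, outside an event of probability $CN^{-11}$. Since $\pi(z)\w(z,z')\le\pi(z')$, we have $|\log\pi(x)-\Lambda_k(x)|\le\log(1/\mu(x))$. This gives (1).

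For $1\le i\le i_0$, consider the contour of radius $3ki$ around $x$. Let $\Pi_i$ be the product of $\w(e)$ over the edges which start within $\ell^\infty$ distance $k$ of it. The $\Pi_i$ are independent and $\EE[\Pi_i^{-\alpha/2}]<\infty$. So all of them are less than $N^{-\eta}$ with probability at most $CN^{-i_0\eta\alpha/2}$. Choose $i_0\ge26/(\eta\alpha)$ and $k'=3ki_0$. A contour with $\Pi_i\ge N^{-\eta}$ satisfies (2), in view of (1).

A walk from $x$ must visit $S_x$ to leave $B(x,k')$. By \eqref{kac}, the capacity in (3) is at most $\sum_{z\in S_x}\pi(z)$.
\end{proof}

\begin{lemma}\label{escape}
For every $\delta>0$ there is $c>0$ such that the following holds for large $N$ and all $x\ne y$. Outside an event of probability $N^{-c}$, we have $N^{-\delta}\le\pi(x)\le N^\delta$ and $\sP^\w_x(H_y<H^+_x)\ge N^{-\delta}$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{regular}(1) with $\eta=\delta/2$, since $\mu(x)$ has a finite negative moment.

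In Lemma~\ref{ratio} we have $e^{2S}=\beta_x\pi(y)/(\beta_y\pi(x))$. So, by the first claim, $\PP(|S|>\frac\delta8\log N)\le N^{-c}$. If $\Gamma\le N^{-\delta/2}$, then $e^{-2\Gamma\cosh s}$ lies between $e^{-2}$ and $1$ for $|s|\le\frac\delta2\log N$. The conditional probability of $|S|>\frac\delta8\log N$ is then bounded below by an absolute constant. Hence $\PP(\Gamma\le N^{-\delta/2})\le CN^{-c}$. The second claim follows, since $\sP^\w_x(H_y<H_x^+)=\Gamma e^S/\beta_x$.
\end{proof}

\section{Proof of the upper bound on the flux}\label{sec:flux}

Fix $b>0$. The parameter $\eta$ is taken small enough in terms of $b$ and $\alpha$, and then $N$ is taken large. We write $A\lesssim B$ if $A\le N^{C\eta}B$ with an absolute constant $C$. In exponents of the form $cb$, the constant depends only on $\alpha$.

The capacity involves $\pi$, which is not a local function of $\w$, so we introduce a local substitute. For deterministic $A\subset D\subsetneq\TT_N$ and $\phi:D^c\to[0,1]$, set
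\[
f(A,D,\phi)=\sum_{x\in A}\mu(x)\,\sE^\w_x\big[\phi(X_{T_D});\,T_D<H_A^+\big].
\]
We abbreviate
\[
f_x(r,R)=f(B(x,r),B(x,R),1),\qquad\cp_x(r,R)=\cp(B(x,r),B(x,R)),
\]
and we set $\Sigma(r,R)=\EE f_x(r,R)$ and $\Sigma(L)=\Sigma(L,2L)$. Only the boundary of $B(x,L)$ contributes to $f_x(L,2L)$, so $\Sigma(L)\le C(L+1)$.

\begin{proposition}\label{flux}
We have $\Sigma(L)\le N^{2b}$ for all $L\le N/10$.
\end{proposition}

Together with Lemma~\ref{compare} below and Markov's inequality, this implies Theorem~\ref{torus}(2). To prove it, we show that if $\Sigma(L)\ge N^b$, then the walk is almost a martingale on a polynomially smaller scale, and that $\Sigma$ is then almost as large on that scale.

\subsection{Concentration of the flux}

\begin{lemma}\label{compare}
On $\cR$, if $2k'\le r\le R/2$ and $R\le N/5$, then $f_x(r,R)\lesssim\cp_x(r,R)\lesssim f_x(r,R)$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{regular}(1). For the second, let $A=B(x,r)$, $D=B(x,R)$ and $h(z)=\sP^\w_z(T_D<H_A)$. Let $y\in A$ have a neighbor outside $A$. A walk from $y$ with $T_D<H_A^+$ visits $S_y\setminus A$. So, by \eqref{kac},
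\[
\pi(y)\sP^\w_y(T_D<H_A^+)\le\sum_{z\in S_y\setminus A}\pi(z)h(z).
\]
The contour $S_y$ meets $A$. Each $z$ in the sum is therefore the end of a path along $S_y$ which starts at some $y'\in A$ and then avoids $A$. By Lemma~\ref{regular}(2),
\[
\pi(z)h(z)\le N^{4\eta}\mu(y')\sP^\w_{y'}(T_D<H_A^+).
\]
We sum over $y$ and $z$. Each $y'$ is used a bounded number of times.
\end{proof}

\begin{lemma}\label{variance}
For $f=f(A,D,\phi)$ we have $\Var f\lesssim1+\EE f$, uniformly in $A$, $D$ and $\phi$.
\end{lemma}

\begin{proof}
The variables $\log W(e)$ are i.i.d.\ with a log-concave density, so they satisfy a Poincar\'e inequality \cite{Bobkov}. Thus $\Var f\le C\sum_e\EE[(\partial_ef)^2]$, where $\partial_e$ is the derivative in $\log W(e)$.

Let $h(z)=\sE^\w_z[\phi(X_{T_D});T_D<H_A]$ and $\bar h(z)=\sum_y\w(z,y)h(y)$. Then $f=\sum_{x\in A}\mu(x)\bar h(x)$, and $\bar h=h$ on $D\setminus A$. Let
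\[
g(z)=\sum_{x\in A}\mu(x)\,\sE^\w_x\big[\#\{0\le t<T_D\wedge H_A^+:X_t=z\}\big].
\]
For $e=(z,y)$, differentiation gives
\[
\partial_ef=\sum_{x\in A}\partial_e\mu(x)\,\bar h(x)+g(z)\w(z,y)\big(h(y)-\bar h(z)\big).
\]
We have $|\partial_e\mu(x)|\le C\mu(x)\one_{z\in B(x,k)}$, so the squares of the first term sum to at most $Cf$. If $z\in A$, the second term is bounded in absolute value by $\mu(z)\bar h(z)$, and these squares also sum to at most $Cf$. If $z\notin D$, it vanishes.

Let now $z\in D\setminus A$, and call the second term $\Delta_e$. Set
\[
D_z=B(z,k')\cap(D\setminus A),\qquad I(z)=\frac{g(z)}{G_{D_z}(z,z)},\qquad V(z)=\sE^\w_z\big[(h(X_{T_{D_z}})-h(z))^2\big].
\]
By optional stopping, $h(y)-h(z)=\sE^\w_y[h(X_{T_{D_z}})-h(z);T_{D_z}<H_z]$. Decomposing the walk from $z$ at its last visit to $z$ before $T_{D_z}$, we obtain
\begin{equation}\label{influence}
|\Delta_e|\le I(z)\,\sE^\w_z|h(X_{T_{D_z}})-h(z)|\le I(z)V(z)^{1/2}.
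\end{equation}

The quantity $I(z)$ is the $\mu$-weighted expected number of successive sojourns which begin at $z$ and end on leaving $D_z$. This has two consequences.

First, $I(z)G_{D_z}(z,z')\le g(z')$ for $z'\in D_z$. Let $v(z')=\sum_y\w(z',y)(h(y)-h(z'))^2$, so that $V(z)=\sum_{z'}G_{D_z}(z,z')v(z')$. Then
\[
\sum_{z\in D\setminus A}I(z)V(z)\le C\sum_{z'\in D\setminus A}g(z')v(z')\le Cf.
\]
The last bound holds because the middle sum is the weighted expected quadratic variation of the martingale $h(X_t)$, $1\le t\le T_D\wedge H_A^+$, and $\phi^2\le\phi$.

Second, on $\cR$, each sojourn requires a new visit to $S_z$, except possibly the first sojourn of a walk started in $B(z,k')$. Hence $I(z)\le C+\sum_{y\in S_z}g(y)$. By Lemma~\ref{regular}(1) and \eqref{kac} we have $g\le N^\eta\pi$, so $I(z)\lesssim1$.

We conclude that $\sum_e(\partial_ef)^2\lesssim f$ on $\cR$. Outside $\cR$, we use \eqref{influence} with $D\setminus A$ in place of $D_z$. This gives $|\Delta_e|\le\sum_x\mu(x)\le N^2$, so the contribution of $\cR^c$ is at most $CN^{-4}$.
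\end{proof}

\subsection{A large flux makes exit laws deterministic}

In this subsection, we assume that $L\le N/10$ and $\Sigma(L)\ge N^b$. In particular $L\ge cN^b$. Set $s_0=LN^{-b/20}$.

\begin{lemma}\label{deterministic}
There is $c_1=c_1(\alpha)>0$ with the following property. Let $B(x_0,s_0)\subset D\subset B(x_0,L/10)$, let $\phi:D^c\to[0,1]$, and let $h(x)=\sE^\w_x[\phi(X_{T_D})]$. There is a deterministic number $\vartheta$ such that, outside an event of probability $N^{-c_1b}$,
\[
\min_{B(x_0,s_0)}h-N^{-c_1b}\le\vartheta\le\max_{B(x_0,s_0)}h+N^{-c_1b}.
\]
If the point reflection about $x_0$ preserves $D$ and exchanges $\phi$ and $1-\phi$ on its outer boundary, then we can take $\vartheta=1/2$.
\end{lemma}

\begin{proof}
Set $r=LN^{-b/5}$, $m=\lceil LN^{-b/10}\rceil$ and $A=B(x_0,s_0)\cap(x_0+m\Z^2)$. The cardinality $|A|$ is of order $N^{b/10}$.

\emph{Small boxes have large capacity.} Cover the square contour of radius $\lfloor3L/2\rfloor$ around $0$ by $CL/r$ boxes $B(y,r)$ centered on it. Every passage from $B(0,L)$ to $B(0,2L)^c$ contains a passage from one of them to $B(y,L/3)^c$. Hence $\cp_0(L,2L)\le\sum_y\cp_y(r,L/3)$, and Lemma~\ref{compare} gives
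\[
\Sigma(L)\lesssim1+(L/r)\,\Sigma(r,L/3).
\]
So $\Sigma(r,L/3)\ge N^{3b/4}$. By Lemmas~\ref{compare} and~\ref{variance}, for each $x$ we have $\cp_x(r,L/3)\ge N^{b/2}$ outside an event of probability $N^{-b/2}$.

\emph{A walk from a point of $A$ rarely visits the others.} For $x\in A$, let
\[
u_x(z)=\sP^\w_z\big(H_{A\setminus\{x\}}<T_{B(x,L/3)}\big).
\]
Comparing the rates of the excursions in $B(x,L/3)$ which meet $B(x,r)$ and which meet $A\setminus\{x\}$, we get, on $\cR$,
\[
\cp_x(r,L/3)\min_{B(x,r)}u_x\le\cp\big(A\setminus\{x\},B(x,L/3)\big)\lesssim|A|.
\]
The last step uses subadditivity and Lemma~\ref{regular}(3). The function $u_x$ is harmonic in $B(x,m/2)$. By \eqref{protect}, $u_x(x)\le K\min_{B(x,r)}u_x$ outside an event of probability $N^{-cb}$. Hence $U=\sum_{x\in A}u_x(x)$ satisfies $\EE U\le|A|N^{-cb}$.

\emph{Conclusion.} Set $w_x=\mu(x)\sP^\w_x(T_D<H_x^+)$. Decomposing at the last visit to $x$, we have
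\[
w_xh(x)=\mu(x)\,\sE^\w_x[\phi(X_{T_D});T_D<H_x^+].
\]
So $f_\phi=f(A,D,\phi)$ and $f_1=f(A,D,1)$ differ by at most $U$ from $\sum_Aw_xh(x)$ and $\sum_Aw_x$ respectively. Lemma~\ref{escape} with $\delta=\eta$ gives $\EE w_x\gtrsim1$, and hence $\EE f_1\gtrsim|A|$. By Lemma~\ref{variance}, $f_\phi$ and $f_1$ have variance $\lesssim|A|$.

By the inequalities of Chebyshev and Markov, outside an event of probability $N^{-c_1b}$, the weighted average $\sum_Aw_xh(x)/\sum_Aw_x$ is within $N^{-c_1b}$ of $\vartheta=\EE f_\phi/\EE f_1$. In the symmetric case $\EE f_\phi=\EE f_{1-\phi}$, so $\vartheta=1/2$.
\end{proof}

We identify $B(0,4L)\subset\TT_N$ with a subset of $\Z^2$.

\begin{lemma}\label{drift}
There is $c_2=c_2(\alpha)\in(0,1/2)$ with the following property. Set $M=N^{c_2b}$ and $\ell=L/M$. With probability tending to $1$, uniformly in $L$, every $x\in B(0,2L)$ has a site $y(x)$ such that
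\[
|x-y(x)|\le\ell/M,\qquad\big|\sE^\w_x\big[X_{T_{B(y(x),\ell)}}\big]-x\big|\le\ell/M.
\]
\end{lemma}

\begin{proof}
Set $c_3=\min(c_1/4,1/40)$ and $s=\lceil LN^{-c_3b}\rceil$, so that $s_0/s\to0$. We consider the sites $y\in s\Z^2\cap B(0,3L)$ and the scales $n=100^js\le L/1000$. There are $o(N^{c_1b})$ pairs $(y,n)$.

We first upgrade the Harnack inequality to high probability. Let $h(x)$ be the quenched probability that the walk from $x$ reaches the far end of the rectangle $y+U_i$ of scale $n$ without leaving it, as in the definition of a crossing. Let $x_0=y+z_i$. By Lemma~\ref{tube}, $h(x_0)\ge c_0/2$ with probability at least $c_0/2$. By \eqref{protect} with radii $s_0$ and $n/2$, we then have $\min_{B(x_0,s_0)}h\ge c_0/(2K)$ with probability at least $c_0/4$.

The number $\vartheta$ of Lemma~\ref{deterministic} is thus at least $c_0/(3K)$. By the same lemma, outside an event of probability $N^{-c_1b}$, some point of $B(x_0,s_0)$ has crossing probability at least $c_0/(4K)$. By Lemma~\ref{circuit} and a union bound, with probability tending to $1$, $\w$ is $K'$-Harnack at all the pairs $(y,n)$, where $K'$ depends only on $\alpha$.

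Let now $h^y(x)$ be one coordinate of $\sE^\w_x[X_{T_{B(y,\ell)}}]-y$. Each Harnack scale reduces the oscillation of a harmonic function by a fixed factor. So the oscillation of $h^y$ on $B(y,s)$ is at most $C\ell(s/\ell)^c$. We apply the symmetric case of Lemma~\ref{deterministic} to an affine function of $h^y$. With probability tending to $1$, for all $y$ and both coordinates,
\[
\max_{B(y,s)}|h^y|\le C\ell\big((s/\ell)^c+N^{-c_1b}\big).
\]
Take for $y(x)$ a point of $s\Z^2$ nearest to $x$. Since $s/\ell$ is of order $N^{-(c_3-c_2)b}$, the lemma holds if $c_2$ is small enough.
\end{proof}

\subsection{Descent to smaller scales}

\begin{proof}[Proof of Proposition~\ref{flux}]
Suppose that $\Sigma(L)\ge N^b$, and work on the event of Lemma~\ref{drift}. Cut the trajectory into \emph{moves}, a move from $x$ lasting until the exit from $B(y(x),\ell)$. A move stays within $C\ell$ of its starting point, and its mean displacement is at most $\ell/M$.

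Let $m=\lfloor cM^2\rfloor$ with $c$ small. During $m$ moves the accumulated drift is at most $cL$, and the martingale part has $L^2$ norm at most $C\sqrt c\,L$. By Doob's inequality, a walk started on the contour of radius $\lfloor3L/2\rfloor$ has probability at least $1/2$ of completing $m$ moves while staying within distance $L/3$ of its starting point.

The excursions from $B(0,L)$ which reach this contour have rate at least $\cp_0(L,2L)$. Each move contains a passage from $B(z,\ell/8)$ to $B(z,\ell/4)^c$, for some $z$ in the set $\lfloor\ell/8\rfloor\Z^2\cap B(0,3L)$, which has at most $CM^2$ points. These passages occur in disjoint time intervals. Therefore
\[
\frac m2\,\cp_0(L,2L)\le\sum_z\cp_z(\ell/8,\ell/4).
\]
With probability at least $1/2$, this holds together with $\cR$ and, by Lemma~\ref{variance}, with $f_0(L,2L)\ge\Sigma(L)/2$. Applying Lemma~\ref{compare} and taking expectations, we obtain
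\begin{equation}\label{descent}
\Sigma(L)\ge N^b\quad\Longrightarrow\quad\Sigma(L)\lesssim\Sigma\big(L/(8M)\big).
\end{equation}

Suppose now that $\Sigma(L_0)>N^{2b}$ for some $L_0\le N/10$. Set $L_j=L_0/(8M)^j$ and $j_1=\lceil1/(c_2b)\rceil$. Each use of \eqref{descent} costs a factor $N^{C\eta}$. If $C\eta j_1\le b$, it follows by induction that $\Sigma(L_j)\ge N^b$ for all $j\le j_1$. But $L_{j_1}\le1$, which contradicts $\Sigma(L)\le C(L+1)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix a small $\delta>0$ and set $N=10L$. Events which concern the walk and the environment in $B(0,4L+1)$ have the same probability on $\Z^2$ and on $\TT_N$. We prove three estimates, in which $c>0$ may depend on $\delta$ and $L$ is large.

\subsection{Lower bound on the range}

We claim that
\begin{equation}\label{range}
\sP_0(R_{3L}\le L^{2-\delta})\le L^{-c}.
\end{equation}
Let $D=B(0,2L)$. For $x\in B(0,L)$, let $e_x=\sP^\w_x(T_D<H_x^+)$. Let $p_x$ be the quenched probability that the walk from $x$ visits at most $L^{2-\delta}$ sites up to $T_{B(x,3L)}$. After its last visit to $x$ before $T_D$, the walk has law $\sP^\w_x(\,\cdot\mid T_D<H_x^+)$. As $D\subset B(x,3L)$, we get
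\[
e_xp_x\le\sP^\w_x\big(T_D<H_x^+,\ \#\{X_0,\dots,X_{T_D}\}\le L^{2-\delta}\big).
\]
In a given excursion in $D$, there are at most $L^{2-\delta}$ sites $x$ such that the part starting at the last visit to $x$ contains at most $L^{2-\delta}$ sites. Comparing rates gives
\[
\sum_{x\in B(0,L)}\pi(x)e_xp_x\le L^{2-\delta}\cp_0(L,2L).
\]
By Proposition~\ref{flux} with $b=\delta/8$ and Lemma~\ref{compare}, $\EE[\cp_0(L,2L)\one_\cR]\le N^{\delta/3}$. By Lemma~\ref{escape} with some $y\notin D$, we have $\pi(x)e_x\ge N^{-\delta/3}$ outside an event of probability $N^{-c}$. Since $\EE p_x=\sP_0(R_{3L}\le L^{2-\delta})$ for all $x$, this probability is at most $CN^{-c}+CN^{2\delta/3}L^{-\delta}$. This proves \eqref{range}.

\subsection{Upper bound on the exit time}

We claim that, for $0<s<\min(1,\kappa)$,
\begin{equation}\label{upper}
\sP_0(T_L>L^{2/s+6\delta})\le L^{-c}.
\end{equation}
Let $D=B(0,L)$. By \eqref{kac}, an excursion from $0$ visits $x$ on average $\pi(x)/\pi(0)$ times. So, on $\cR$ and with $\eta=\delta/2$, Lemma~\ref{regular}(3) gives
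\[
\sE^\w_0[T_L]\le\frac{G_D(0,0)}{\pi(0)}\sum_{x\in D}\pi(x)\le CN^{\delta}\,\frac{G_D(0,0)}{\pi(0)}\sum_{x\in D}G_{B(x,k')}(x,x).
\]
By Lemma~\ref{escape}, $G_D(0,0)\le N^\delta$ and $\pi(0)\ge N^{-\delta}$ outside an event of probability $N^{-c}$. By Lemma~\ref{traps} and the subadditivity of $t\mapsto t^s$, the $s$-th moment of the last sum is at most $CL^2$. So this sum exceeds $L^{2/s+\delta}$ with probability at most $CL^{-s\delta}$. Markov's inequality under $\sP^\w_0$ now gives \eqref{upper}.

\subsection{Lower bound due to traps}

We claim that
\begin{equation}\label{lower}
\sP_0\big(T_{L+1}<L^{(2-2\delta)/\kappa}\big)\le\sP_0(R_L\le L^{2-\delta})+e^{-cL^\delta}.
\end{equation}
Call a time \emph{fresh} if the walk is then at a site $x$ for the first time, and $x$ has an unvisited neighbor. Each new site is entered from a site whose first visit was fresh. So there are at least $(R_L-1)/4$ fresh times before $T_L$.

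At a fresh time, choose an unvisited neighbor $y$. Given the past, the environments at $x$ and $y$ are still independent with their original law. Let $m=\lceil L^{(2-2\delta)/\kappa}\rceil$. As $\w(0,e_1)$ has law $\mathrm{Beta}(\alpha,3\alpha)$, the next $2m$ steps alternate between $x$ and $y$ with conditional probability
\[
\EE[\w(0,e_1)^m]^2\ge cm^{-6\alpha}=cm^{-\kappa}.
\]
We make this trial at every other fresh time, so that each outcome is known when the next trial starts. The first $\lfloor L^{2-\delta}/10\rfloor$ trials all fail with probability at most $e^{-cL^\delta}$. If $R_L>L^{2-\delta}$, they all start before $T_L$, and any success gives $T_{L+1}\ge2m$. This proves \eqref{lower}.

\subsection{Conclusion}

We apply the Borel--Cantelli lemma to \eqref{range}, \eqref{upper} and \eqref{lower} along geometric sequences, and use the monotonicity of $T_L$ and $R_L$. We then let $\delta\to0$ and $s\to\min(1,\kappa)$. Since $R_L\le T_L+1$ and $R_L\le(2L+1)^2+1$, we get the two limits of Theorem~\ref{main}. The statements at time $n$ follow by choosing $L$ with $T_L\le n<T_{L+1}$.

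\section*{Appendix}

\begin{lemmaA}
Let $\gamma$ and $\gamma'$ be finite nearest neighbor paths in $\Z^2$, with displacements $\Delta$ and $\Delta'$. There are at least $|\Delta\wedge\Delta'|$ points $x\in\Z^2$ such that $x+\gamma$ meets $\gamma'$.
\end{lemmaA}

\begin{proof}
We may assume that $\Delta\wedge\Delta'\ne0$. For any $z\in\Z^2$, the sets $z+\gamma+\Z\Delta$ and $\gamma'+\Z\Delta'$ are bi-infinite lattice paths which stay at bounded distance from two transverse lines. They therefore share a vertex. So every coset of $\Z\Delta+\Z\Delta'$ contains a suitable $x$, and there are $|\Delta\wedge\Delta'|$ cosets.
\end{proof}

\end{document}
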